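\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\spn}{span}

\title{An entropy-based proof of the\\ algorithmic Bogolyubov--Ruzsa lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the \emph{algorithmic quasipolynomial Bogolyubov--Ruzsa lemma} of Ben-Sasson, Ron-Zewi, Tulsiani and Wolf \cite{BRTW}, which finds a large subspace of $A+A+A+A$ from membership queries to a set $A\subseteq\F_2^n$ of density $\alpha$. Two entropy maximizations and Pinsker's inequality replace the Croot--Sisask sampling argument. The algorithm calls Goldreich--Levin once, on $A$ itself, and searches the affine subspaces defined by the resulting characters.

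The proof also lowers the codimension from $O(L^4)$ to $O(L^2\log(1+L))$, where $L=\log(1/\alpha)$, and it lowers the running time. To our knowledge, the best previous bound on the codimension, even without an algorithm, was $O(L^3)$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

When Sanders \cite{San} applied the almost-periodicity method of Croot and Sisask \cite{CS} to the Bogolyubov--Ruzsa lemma, he improved its bound exponentially. The lemma says that if $A\subseteq\F_2^n$ has density $\alpha$, then $4A=A+A+A+A$ contains a subspace whose codimension is bounded in terms of $\alpha$. The classical bound is $O(\alpha^{-2})$. Sanders obtained $O(L^4)$, where throughout this paper $L=\log(1/\alpha)$.

Ben-Sasson, Ron-Zewi, Tulsiani and Wolf \cite[Theorem 4.8]{BRTW} showed that such a subspace can be found efficiently. Given membership queries to $A$, their algorithm attains codimension $O(L^4)$, fails with probability at most $\gamma$, and runs in time $2^{O(L^4)}\cdot\mathrm{polylog}(1/\gamma)\cdot n^3\log n$. It simulates the existence proof step by step. An approximate test for popular sums feeds an approximate test for good sample sequences. This feeds a test for almost-periods, which is then handed to the Goldreich--Levin algorithm. Errors have to be followed through every layer.

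\medskip
\textbf{Results.} We give a simpler proof of this theorem, with better bounds. Theorem~\ref{thm:main} attains codimension $O(L^2\log(1+L))$ in time
\[
 \mathrm{poly}(1/\alpha,\log(1/\gamma))\cdot n^2\log n\;+\;2^{O(L^3\log(1+L))}\cdot n\log(1/\gamma).
\]
There are two simplifications. First, the almost-periods come from maximizing two entropy functionals (Section~\ref{subsec:ap}), with no moment inequality, tail bound or counting of sample sequences. Second, the subspace can be defined by large Fourier coefficients of $A$ itself (Section~\ref{subsec:subspace}). There are only $\mathrm{poly}(1/\alpha)$ of these, so the algorithm can try all small sets of them and never has to compute an almost-period. Apart from basic facts about entropy and the Fourier transform, we quote only Hoeffding's bound and the Goldreich--Levin theorem, both for the algorithm alone.

In \cite{BRTW} the theorem is inserted into the framework of Tulsiani and Wolf \cite{TW} to obtain a quasipolynomial quadratic Goldreich--Levin theorem. Our statement implies theirs and can be used in its place. We do not repeat that application, for which polynomial bounds are now available \cite{ADGG}.

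\medskip
\textbf{Earlier work.} Three recent papers improve Sanders's existence theorem. Fei \cite{Fei} obtains codimension $O(L^3)$ in $4A$ by finding a martingale in the Croot--Sisask argument. Hosseini, Kelley and Lovett \cite{HKL} independently obtain the same bound, as well as $O(L^2)$ in $8A$. Polcyn, Reiher and Schoen \cite{PRS} obtain $O(L^2)$ in $12A$ from a new entropy inequality applied in the dual group.

The argument of \cite{HKL} for $4A$ is the shortest of these and the closest to ours. Following Lee \cite{Lee}, it replaces $A$ by an exponential density chosen by optimization. It then applies an exponential-moment version of Croot--Sisask sampling to that density. We also replace $A$ by an optimizer, but we need no formula for it and do not approximate it by samples.

\medskip
\textbf{Entropy vs.\ sampling.} Our ingredients have known sources. Comparing an extremal random variable with its sums and its conditioned versions is the strategy of Gowers, Green, Manners and Tao \cite{GGMT}. Conditioning to make mutual information small is known as correlation rounding \cite{BRS,RT}. Our first functional is a mean-field free energy, a notion linked to correlation rounding by Jain, Koehler and Risteski \cite{JKR}. Conditioning plays the part of drawing one more sample in \cite{CS}, and distributions of almost-periods appear in \cite{Fei}. The passage to a subspace by repeated convolution and Chang's theorem is due to Sanders. Running Goldreich--Levin on $A$ is how the classical lemma was made algorithmic in \cite{TW}.

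What we add is the pair of functionals in Proposition~\ref{prop:ap} and the reduction of the algorithm to a search. Our almost-periodicity statement concerns a smoothed version of $A$ that depends on a test function. This is all the main theorem needs, but it does not recover the two-sided estimates for the original convolution proved in \cite{CS,BRTW,Fei,HKL}.

\section{Preliminaries}\label{sec:prelim}

We write $G=\F_2^n$. Logarithms are natural unless a base is shown. For a random variable $X$, the symbols $X',X_1,X_2,\dots$ denote copies of $X$ that are independent of everything else.

\begin{lemma}[Hoeffding's bound]\label{lem:hoeffding}
The average of $q$ independent samples of a $\{0,1\}$-valued random variable is within $\eps$ of its mean with probability at least $1-2\exp(-2\eps^2q)$.
\end{lemma}

For $f,g:G\to\mathbb{R}$ put $\widehat f(t)=\E_{x\in G}f(x)(-1)^{t\cdot x}$ and $f*g(x)=\E_{y\in G}f(y)g(x+y)$. Parseval's identity reads $\sum_t\widehat f(t)^2=\E_xf(x)^2$. For a $G$-valued random variable $X$ put $\widehat\mu_X(t)=\E(-1)^{t\cdot X}$. These coefficients multiply when independent variables are added, and
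\begin{equation}\label{eq:inversion}
 \E f(X)=\sum_{t\in G}\widehat f(t)\,\widehat\mu_X(t).
\end{equation}
When $X$ is uniform on a set $A$ we write $\widehat\mu_A$, so that $\sum_t\widehat\mu_A(t)^2=|G|/|A|$. We set $\Spec_\rho(X)=\{t:|\widehat\mu_X(t)|\ge\rho\}$, and likewise for sets.

We use the standard properties of Shannon entropy $H$ and of mutual information $I(P;Q)=H(P)-H(P\mid Q)$; see \cite{CT}. In particular, $H(Y)\le H(X+Y)\le\log|G|$ for independent $X$ and $Y$. The total variation distance $\tv(X,Y)$ is the maximum of $|\E f(X)-\E f(Y)|$ over $[0,1]$-valued functions $f$. It does not increase if we apply the same map, or add the same independent variable, to both arguments. Pinsker's inequality says that relative entropy is at least $2\tv^2$. Comparing a joint law with the product of its marginals, and then adding the coordinates, gives
\begin{equation}\label{eq:pinsker}
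 2\,\tv(P+Q,\;P'+Q')^2\le I(P;Q)
\end{equation}
for any jointly distributed $G$-valued $P$ and $Q$. Comparing a bit $b$ with a uniform bit gives $H(b)\le\log2-\frac12\big(\E(-1)^b\big)^2$. From the latter one gets Chang's theorem \cite{Cha} by the argument of Impagliazzo, Moore and Russell \cite{IMR}.

\begin{lemma}[Chang's theorem]\label{lem:chang}
If $\Lambda\subseteq\Spec_{1/2}(X)$ is linearly independent, then $|\Lambda|\le8(\log|G|-H(X))$.
\end{lemma}

\begin{proof}
Extend $\Lambda$ to a basis $t_1,\dots,t_n$. Then $H(X)\le\sum_iH(t_i\cdot X)\le n\log2-|\Lambda|/8$.
\end{proof}

\section{An entropy-based proof of almost-periodicity}\label{sec:ap}

For comparison, sampling produces almost-periods of accuracy $1/\lambda$ from about $\lambda^2\log(\lambda/\alpha)$ samples, and each sample costs a factor $\alpha$ in density \cite[Proposition 3.2]{BRTW}. In the relevant range, where $\lambda$ has order $L$, this is an entropy loss of order $\lambda^2L^2$. The loss below is $\lambda^2\log(1+L)$.

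\subsection{Almost-periodicity after smoothing}\label{subsec:ap}

Call a random variable $Y$ a \emph{smoothing} of $A$ if it is distributed as $a+Z$, where $a$ is uniform on $A$ and $Z$ is independent of $a$. A smoothing satisfies $H(Y)\ge\log|A|$ and $|\widehat\mu_Y|\le|\widehat\mu_A|$. Adding an independent variable to it gives another smoothing.

\begin{proposition}[Almost-periodicity after smoothing]\label{prop:ap}
Let $A\subseteq G$ have density at least $\alpha=e^{-L}$, let $f:G\to[0,1]$ and let $\lambda>0$. There exist a smoothing $Y$ of $A$ and an independent $G$-valued random variable $X$ such that:
\begin{enumerate}
\item $\E f(Y+Y')\ge\E_{a,a'\in A}f(a+a')-L/\lambda$;
\item $H(X)\ge\log|G|-\lambda^2\log(1+L)$;
\item $\tv(Y+Y',\;Y+Y'+X+X')\le1/\lambda$.
\end{enumerate}
\end{proposition}

The idea is that $X+Y$ and $X+Y'$ add up to $Y+Y'$, whereas independent copies of them add up to $Y+Y'+X+X'$. So the third property holds if these two variables are nearly independent. If they are not, then one of two moves makes progress. When $H(X+Y)-H(Y)$ is large we replace $Y$ by $X+Y$, and when it is small we condition $X$ on $X+Y'$. We choose $Y$ and $X$ so that neither move helps.

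\begin{proof}
Choose $Y$ among the smoothings of $A$ to maximize
\[
 \Phi(Y)=H(Y)+\lambda\,\E f(Y+Y').
\]
For $X$ independent of $Y$, put $J(X)=H(X+Y)-H(Y)$, which lies in $[0,L]$. With $Y$ fixed, choose the law of $X$ among all laws on $G$ to maximize
\[
 \Psi(X)=H(X)-\lambda^2\log(1+J(X)).
\]
Both maxima exist by compactness. Comparing $Y$ with the uniform variable on $A$ gives the first property, since $H(Y)-\log|A|\le L$. Comparing $X$ with the uniform variable on $G$ gives the second, since $H(X)\ge\Psi(X)$.

For the third property, let $\delta$ be the distance in question, and write
\[
 P=X+Y,\qquad Q=X+Y',\qquad I=I(P;Q),\qquad J=J(X).
\]
As $P+Q=Y+Y'$, inequality \eqref{eq:pinsker} says that
\begin{equation}\label{eq:one}
 2\delta^2\le I.
\end{equation}
Since $P$ is a smoothing of $A$, we have $\Phi(P)\le\Phi(Y)$, and so
\begin{equation}\label{eq:two}
 J\le\lambda\big(\E f(Y+Y')-\E f(Y+Y'+X+X')\big)\le\lambda\delta.
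\end{equation}
Next let $X^q$ have the law of $X$ conditioned on $Q=q$, and let $\E_q$ denote the average over the law of $Q$. Since $H(X,Q)=H(X)+H(Y)$, and since $Y$ is independent of $(X,Q)$,
\[
 \E_qH(X^q)=H(X\mid Q)=H(X)-J,\qquad
 \E_qJ(X^q)=H(P\mid Q)-H(Y)=J-I.
\]
By concavity, $\log(1+J(X^q))\le\log(1+J)+(J(X^q)-J)/(1+J)$. Hence
\begin{equation}\label{eq:three}
 0\ge\E_q\Psi(X^q)-\Psi(X)\ge-J+\frac{\lambda^2I}{1+J}.
\end{equation}
Using \eqref{eq:one}, \eqref{eq:three} and \eqref{eq:two} in turn, we obtain
\[
 2(\lambda\delta)^2\le\lambda^2I\le J(1+J)\le\lambda\delta+(\lambda\delta)^2.
\]
Therefore $\lambda\delta\le1$.
\end{proof}

\subsection{Passing to a subspace}\label{subsec:subspace}

We now follow Sanders in adding many copies of $X$, which suppresses the Fourier coefficients outside $\Spec_{1/2}(X)$. We also discard the characters at which $\widehat\mu_A$ is already small. This costs nothing, and it is what makes the subspace easy to find.

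\begin{corollary}[A subspace defined by the spectrum of $A$]\label{cor:subspace}
Let $A\subseteq G$ have density at least $\alpha=e^{-L}$, let $f:G\to[0,1]$ and let $\eps\in(0,1)$. Put
\[
 \ell=\Big\lceil\log_2\frac{2}{\eps\sqrt\alpha}\Big\rceil,\qquad
 d=\big\lfloor32\,\eps^{-2}(L+\ell)^2\log(1+L)\big\rfloor.
\]
There exist a linearly independent set $\Lambda\subseteq\Spec_{\eps\sqrt\alpha/4}(A)$ with $|\Lambda|\le d$ and a coset $W$ of $\Lambda^\perp$ such that
\[
 \E_{x\in W}f(x)\ge\E_{a,a'\in A}f(a+a')-\eps.
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:ap} with $\lambda=2(L+\ell)/\eps$, and set $B=Y+X_1+\dots+X_\ell$. The third property and the triangle inequality give $\tv(Y+Y',B+B')\le\ell/\lambda$. By the first property,
\begin{equation}\label{eq:B}
 \E f(B+B')\ge\E_{a,a'\in A}f(a+a')-\eps/2.
\end{equation}

Let $\Lambda$ be a maximal linearly independent subset of $\Spec_{2^{-\ell}}(A)\cap\Spec_{1/2}(X)$. It lies in the required spectrum because $2^{-\ell}\ge\eps\sqrt\alpha/4$. The second property and Lemma~\ref{lem:chang} give $|\Lambda|\le8\lambda^2\log(1+L)$, so $|\Lambda|\le d$. Any $t\notin\spn\Lambda$ lies outside one of the two spectra, and therefore
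\[
 |\widehat\mu_B(t)|\le|\widehat\mu_A(t)|\,|\widehat\mu_X(t)|^\ell\le2^{-\ell}.
\]
Let $U$ be an independent uniform element of $\Lambda^\perp$, so that $\widehat\mu_U$ is the indicator function of $\spn\Lambda$. By \eqref{eq:inversion}, Cauchy--Schwarz and Parseval,
\begin{align*}
 \big|\E f(B+B')-\E f(B+B'+U)\big|
 &=\Big|\sum_{t\notin\spn\Lambda}\widehat f(t)\,\widehat\mu_B(t)^2\Big|\\
 &\le2^{-\ell}\sum_t|\widehat f(t)|\,|\widehat\mu_A(t)|
 \le\frac{2^{-\ell}}{\sqrt\alpha}\le\frac\eps2.
\end{align*}
Combine this with \eqref{eq:B}, and take $W=z+\Lambda^\perp$ for the best value $z$ of $B+B'$.
\end{proof}

Since $B$ is a smoothing of $A$, the same proof gives a coset $W$ with this lower bound for $\E_{a,a'\in A,\,x\in W}f(a+a'+x)$. For small fixed $\eps$, that conclusion can require codimension $\Omega(L^2)$, by \cite[Theorem 4]{HKL}. So at most the factor $\log(1+L)$ can be saved along these lines.

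\section{An improved Bogolyubov--Ruzsa lemma}\label{sec:br}

We use Corollary~\ref{cor:subspace} twice, with different test functions. The indicator function of $A+A$ gives the existence theorem. The acceptance probability of a membership test for $A+A$ gives the algorithm, which finds the spectrum of $A$ by the following classical result \cite{GL}.

\begin{theorem}[Goldreich--Levin]\label{thm:gl}
Given $\tau,\gamma\in(0,1/2)$ and oracle access to $h:G\to\{0,1\}$, a randomized algorithm running in time $\mathrm{poly}(1/\tau,\log(1/\gamma))\cdot n^2\log n$ outputs a list of $O(\tau^{-2})$ vectors. With probability at least $1-\gamma$, the list contains every $t$ with $|\widehat h(t)|\ge\tau$.
\end{theorem}

This is usually stated for $\pm1$-valued functions, as in \cite{TW}. Apply that version to $1-2h$ and add $0$ to the list.

\subsection{The existence of the subspace}\label{subsec:existence}

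\begin{theorem}[Bogolyubov--Ruzsa lemma]\label{thm:existence}
If $A\subseteq G$ has density at least $\alpha=e^{-L}$, then $4A$ contains a subspace of codimension $O(L^2\log(1+L))$.
\end{theorem}

\begin{proof}
If $\alpha\ge2/3$, then $A+A=G$. Otherwise apply Corollary~\ref{cor:subspace} to the indicator function of $A+A$ with $\eps=1/10$, noting that $\ell=O(L)$. We obtain a subspace $V$ of the stated codimension, and a coset $W$ of $V$ such that $S=W\cap(A+A)$ has size at least $\frac9{10}|W|$. For each $v\in V$ the subsets $S$ and $S+v$ of $W$ must meet, so $v\in S+S\subseteq4A$.
\end{proof}

\subsection{The algorithmic version}\label{subsec:algorithm}

We can now prove the main theorem. Since $\log(1+L)\le L$, and since the codimension is $0$ when $\alpha\ge2/3$, it contains \cite[Theorem 4.8]{BRTW}.

\begin{theorem}[Algorithmic Bogolyubov--Ruzsa lemma]\label{thm:main}
Let $\alpha=e^{-L}\in(0,1]$ and $\gamma\in(0,1/2)$. Given $\alpha$, $\gamma$ and oracle access to $h:\F_2^n\to\{0,1\}$ with $\E h\ge\alpha$, a randomized algorithm outputs a basis of $V^\perp$ for a subspace $V$ of codimension $O(L^2\log(1+L))$. With probability at least $1-\gamma$,
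\[
 h*h*h*h(v)\ge\frac{\alpha^4}{605}\,2^{-\codim V}>0\qquad\text{for every }v\in V.
\]
The running time is
\[
 \mathrm{poly}(1/\alpha,\log(1/\gamma))\cdot n^2\log n\;+\;2^{O(L^3\log(1+L))}\cdot n\log(1/\gamma).
\]
\end{theorem}

\begin{proof}
Let $A=\{x:h(x)=1\}$ and $r=h*h$. If $\alpha\ge2/3$, then $r\ge1/3$ everywhere and we output $V=G$. Assume from now on that $\alpha<2/3$. Let $d=O(L^2\log(1+L))$ be as in Corollary~\ref{cor:subspace} with $\eps=1/10$, and let $m=\lceil10/\alpha^2\rceil$.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\smallskip
\texttt{Sum-Test}$(x)$
\begin{itemize}
\item[-] Draw $y_1,\dots,y_m\in G$ uniformly and independently. Accept if $h(y_i)=h(x+y_i)=1$ for some $i$.
\end{itemize}
\texttt{Find-Subspace}
\begin{itemize}
\item[-] Run Goldreich--Levin on $h$ with threshold $\alpha^{3/2}/40$ and failure probability $\gamma/2$. Call the list $K$.
\item[-] List all pairs $(\Lambda,W)$ in which $\Lambda\subseteq K$ is linearly independent, $|\Lambda|\le d$, and $W$ is a coset of $\Lambda^\perp$. Let $N$ be their number.
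\item[-] For each pair, run \texttt{Sum-Test} on $\lceil50\log(4N/\gamma)\rceil$ independent uniform points of $W$. Its \emph{score} is the fraction accepted.
\item[-] Output $\Lambda$ from a pair with the highest score, so that $V=\Lambda^\perp$.
\end{itemize}
\smallskip
\end{minipage}}
\end{center}

The test accepts $x$ with probability $f(x)=1-(1-r(x))^m\le m\,r(x)$. Since $u(1-u)^m\le1/m$ for $u\in[0,1]$,
\[
 \E_{a,a'\in A}\big[1-f(a+a')\big]
 =\frac{\E_{x\in G}\,r(x)(1-r(x))^m}{(\E h)^2}\le\frac1{\alpha^2m}\le\frac1{10}.
\]

With probability at least $1-\gamma/2$, the list $K$ contains $\Spec_{\sqrt\alpha/40}(A)$, because $\widehat h=(\E h)\,\widehat\mu_A$. Given $K$, the score of $(\Lambda,W)$ is an average of independent bits with mean $\E_{x\in W}f(x)$. By Lemma~\ref{lem:hoeffding} and a union bound, all scores are within $1/10$ of their means with probability at least $1-\gamma/2$. Suppose that both events occur.

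By Corollary~\ref{cor:subspace}, some listed pair has mean at least $8/10$. The winning pair $(\Lambda,W)$ therefore has $\E_{x\in W}f(x)\ge6/10$. For $v\in V=\Lambda^\perp$ we have $W+v=W$, and so
\[
 \E_{x\in W}f(x)f(x+v)\ge\E_{x\in W}\big[f(x)+f(x+v)-1\big]\ge\frac15.
\]
As $r\ge f/m$ and $m\le11/\alpha^2$, it follows that
\[
 h*h*h*h(v)=\E_{x\in G}\,r(x)r(x+v)\ge\frac{2^{-\codim V}}{5m^2}\ge\frac{\alpha^4}{605}\,2^{-\codim V}.
\]

The call to Goldreich--Levin accounts for the first term of the running time. Since $|K|=O(\alpha^{-3})$, there are at most $(2|K|+1)^d=2^{O(dL)}$ systems of at most $d$ equations $t\cdot x=b$ with $t\in K$ and $b\in\F_2$, and this bounds $N$. Checking a system for independence, or drawing a uniform solution, takes time $O(d^2n)$ by Gaussian elimination. One run of \texttt{Sum-Test} takes time $O(mn)$. The remaining steps therefore take time $2^{O(dL)}\cdot n\log(1/\gamma)$, which is the second term.
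\end{proof}

\end{document}
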